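\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\bbr}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\tv}{\tilde v}
\newcommand{\tw}{\tilde w}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\sE}{\mathscr E}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\sgn}{sgn}

\title[Glimm-Lax decay for Navier-Stokes]{Glimm-Lax decay for 1D barotropic Navier-Stokes equations, uniformly in the viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}
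\subjclass[2020]{35Q35, 76N10, 35L65}
\keywords{1D barotropic Navier-Stokes system, Active potential, Glimm-Lax theory, One-sided estimate, Inviscid limit}

\begin{document}

\begin{abstract}
We prove that the decay theorem of Glimm and Lax holds for the one-dimensional barotropic Navier-Stokes system, with constants independent of the viscosity. The initial data only need to be close to a constant state in $L^\infty$, and their total variation may be infinite on every interval. After one viscous time, the velocity and the active potential have total variation $O(1/t)$ per unit length. In particular, periodic solutions decay like $1/t$ uniformly in the viscosity, and every inviscid limit satisfies the Glimm-Lax estimate. The result covers every genuinely nonlinear pressure and every smooth positive density-dependent viscosity. The proof rests on a maximum principle for two nonlocal derivatives of the active potential.
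\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In mass Lagrangian coordinates, a viscous barotropic gas on the line obeys
\begin{equation}\label{NS}
\left\{\begin{array}{l}
v_t-u_x=0,\\
u_t+p(v)_x=\eps\,(\nu(v)u_x)_x,
\end{array}\right.
\end{equation}
where $v=1/\rho$ is the specific volume, $u$ is the velocity and $\eps>0$. We write $U=(v,u)$ and fix a state $\bar U=(\bar v,\bar u)$ with $\bar v>0$. The functions $p,\nu$ are smooth near $\bar v$, and
\begin{equation}\label{law}
p'(\bar v)<0,\qquad p''(\bar v)>0,\qquad \nu(\bar v)>0 .
\end{equation}
The Eulerian laws $p=\rho^\gamma$, $\mu=\rho^\alpha$ become $p=v^{-\gamma}$, $\nu=v^{-1-\alpha}$. They satisfy \eqref{law} for all $\gamma\ge1$ and $\alpha\in\bbr$.

When $\eps=0$, the nonlinearity alone regularizes and damps the flow. Glimm and Lax \cite{GL} proved, for a class of genuinely nonlinear $2\times2$ systems, that data close to a constant in $L^\infty$ generate entropy solutions with
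\begin{equation}\label{GL}
\TV(U(t);I)\le C\Big(\frac{|I|}{t}+\eta\Big)\qquad\mbox{for every interval } I,
\end{equation}
where $\eta$ is small with the data. As a consequence, periodic solutions decay like $1/t$. Bianchini-Colombo-Monti \cite{BCM} gave another proof under weaker structural assumptions. These proofs follow individual waves in the Glimm scheme \cite{Glimm} or in front tracking.

The question treated here is whether \eqref{GL} holds for the viscous flow, uniformly in $\eps$. For a scalar law this follows from Oleinik's maximum principle \cite{Ol}. For systems, Bianchini-Bressan \cite{BB} obtained uniform BV bounds with artificial viscosity, and Haspot-Jana \cite{HJ1} treated a class of nonlinear viscosity matrices; see also the survey \cite{Br}. These theorems propagate a small total variation, so they do not apply to the data of \cite{GL}. Recently, Haspot-Jana \cite{HJ2} derived Oleinik estimates by vanishing viscosity for a class of Temple systems, a structure that gas dynamics does not have.

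For the system \eqref{NS}, Liu-Yu \cite{LY} studied small BV data at fixed viscosity. Inviscid limits were obtained by Chen-Perepelitsa \cite{CP} for finite energy data, and by Chen-Kang-Vasseur \cite{CKV} for small BV solutions of the Euler equations. Neither of these two works bounds the variation of the viscous solutions. We know of no earlier estimate of the form \eqref{GL} for \eqref{NS} that is uniform in $\eps$.

Our starting point is the active potential, or effective viscous flux,
\begin{equation}\label{def-w}
w:=-p(v)+\eps\nu(v)u_x .
\end{equation}
Constantin-Drivas-Nguyen-Pasqualotto \cite{CDNP} on the torus, and Kang-Vasseur \cite{KV} on the line, used a maximum principle to propagate the sign condition $w\le0$ when $\alpha\le\gamma\le\alpha+1$. This bounds $u_x$ from above and excludes the vacuum. That bound is of order $1/\eps$. In this article we build from $w$ two other quantities whose sign is propagated, up to a small error in $L^1$. They give one-sided bounds of order $1/t$, and hence \eqref{GL}.

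\subsection{Main results}
A weak solution means a bounded distributional solution of the Cauchy problem with $u_x\in L^2_{loc}([0,\infty)\times\bbr)$. We write $C_b^\infty$ for the smooth functions that are bounded together with all their derivatives.

\begin{theorem}\label{thm:main}
Assume \eqref{law}. There are $C,c>0$, depending only on $p,\nu,\bar v$, such that for every $\eta\in(0,1)$ there is $\delta\in(0,\eta)$ with the following property. Let $\eps>0$ be arbitrary, and let
\[
\|U_0-\bar U\|_{L^\infty(\bbr)}\le\delta .
\]
Then \eqref{NS} has a global weak solution with datum $U_0$ such that $|U-\bar U|\le C\eta$ and, for all $t\ge\eps$ and all open intervals $I$,
\begin{equation}\label{main1}
\TV(u(t);I)+\TV(w(t);I)\le C\Big(\frac{|I|}{t}+\eta\Big).
\end{equation}
Moreover, there is a function $\tv$ such that, for the same $t$ and $I$,
\begin{equation}\label{main2}
\TV(\tv(t);I)\le C\Big(\frac{|I|}{t}+\eta\Big),\qquad
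\|v(t)-\tv(t)\|_{L^\infty}\le C\delta e^{-ct/\eps}.
\end{equation}
If $U_0\in C_b^\infty$, then $U$ is the unique smooth solution. If $U_0$ is periodic, so are $U$ and $\tv$.
\end{theorem}

\begin{corollary}\label{cor}
Let $U^\eps$ be the solutions given by Theorem \ref{thm:main}.

{\rm (i)} If $U_0$ has period $L$ and mean value $U_*$, then
\[
\|U^\eps(t)-U_*\|_{L^\infty}\le C\,\frac{L+\eps}{t},\qquad \forall t\ge\eps .
\]

{\rm (ii)} Every sequence $\eps\to0$ has a subsequence along which $U^\eps(t)$ converges in $L^1_{loc}(\bbr)$ for each $t>0$. The limit solves the Euler system with datum $U_0$, and it satisfies the energy inequality and \eqref{GL}.
\end{corollary}

\begin{remark}
The remainder in \eqref{main2} cannot be dropped. The viscosity does not act on $v$, and the jumps of $v_0$ persist with exponentially decaying size (Hoff \cite{Hoff}). This is why \eqref{main1} involves $w$ in place of $p(v)$.
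\end{remark}

\begin{remark}
No behavior at infinity is prescribed, and the data are not regularized as $\eps\to0$. As in \cite{GL}, the amplitude has to be small. We do not address uniqueness of the inviscid limit for such rough data.
\end{remark}

\section{Proof of Theorem \ref{thm:main}}

\subsection{Idea of Proof}
For the viscous Burgers equation, $Z=tu_x-1$ solves $Z_t+(uZ)_x=\eps Z_{xx}$, so it stays negative. For a system, a viscous shock of one family forces the Riemann invariant of the other family throughout its lifetime. As in \cite{BB}, we therefore need a decomposition of the gradient that is exact on traveling waves.

The active potential provides an explicit one. Let $\eps=1$ and $\cA a=(\nu(v)a)_t-p'(v)a$. Then
\[
w_t=\cA v_t,\qquad w_x=\cA v_x,\qquad v_{tt}=w_{xx}.
\]
On a shock profile of speed $s$ we have $w_x=s^2v_x$, so the derivatives of the profile are eigenfunctions of $\cA$ with eigenvalue $s^2$. Hence one of the two functions
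\[
g_\pm=\cA^{-1/2}w_t\pm w_x
\]
vanishes on it. In general, $g_\pm$ solve scalar equations that have a maximum principle, with sources made of $2\times2$ determinants.

We assume a priori that the variation is $O(\eta)$ on intervals of length $\eta t$, and show that the sources have mass $o(\eta^2)$ on squares of side $\eta t$. A characteristic crosses $O(1/\eta)$ such squares while the time doubles. The analogue of $Z$ therefore keeps its sign up to an error $o(\eta)$ in the variation. As in \cite{GL,BCM}, the one-sided bound and a bound on averages then control the amplitude, and this improves the a priori assumption.

\subsection{Local estimates and the a priori assumption}
The statement is invariant under a common rescaling of $t,x,\eps$, so we take $\eps=1$. We also normalize $\bar u=0$ and $p(\bar v)=0$, and put
\[
c_0=\sqrt{-p'(\bar v)},\quad \nu_0=\nu(\bar v),\quad \sigma(v)=\int_{\bar v}^v\nu,\quad \Gamma=-p'(v)+\nu'(v)v_t .
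\]
Until Section \ref{sec:end}, $U_0\in C_b^\infty$. From \eqref{NS} and \eqref{def-w},
\begin{equation}\label{ids}
U_t=(u_x,w_x),\quad v_{tt}=w_{xx},\quad \sigma(v)_t=w+p(v),\quad w_t=\nu w_{xx}+\Gamma v_t .
\end{equation}

\begin{lemma}\label{lem:loc}
If $a:=\|U_0-\bar U\|_{L^\infty}$ is small enough, there is a unique solution in $C_b^\infty([0,1]\times\bbr)$. It satisfies $|U-\bar U|\le Ca$ and, for $0<t_1\le t\le1$,
\begin{equation}\label{loc}
|w|+|w_t|+|w_x|+|v_t|+|v_{tt}|+\|u_{tt}(t)\|_{L^2(x,x+1)}\le C(t_1)a .
\end{equation}
\end{lemma}

The proof is in Appendix \ref{app:A}.

We choose four constants in this order: $B\ge1$ large, $\eta$ small, $T_0$ large, $\delta$ small. It suffices to prove the theorem for small $\eta$. We set
\[
A:=B\eta\ll1 .
\]
The constants $C,c$ depend only on $p,\nu,\bar v$. A quantity is $o(\eta^k)$ if, for fixed $B$, its ratio to $\eta^k$ can be made as small as we wish by the successive choice of $\eta,T_0,\delta$, uniformly in the solution and in the time $T$ below. For $\Lambda>0$, let
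\[
[Y]_\Lambda:=\sup_{|I|=\Lambda}\int_I\|Y\|_{L^2(y,y+1)}\,dy .
\]If $|I|=\Lambda\ge1$, then $\int_I|Y|\le2[Y]_\Lambda$.

By iterating Lemma \ref{lem:loc}, the solution exists on $[0,T_0]$, and
\begin{equation}\label{early}
|U-\bar U|\le C(T_0)\delta\ \mbox{ on }[0,T_0],\qquad
|w|+|w_t|+|U_t|\le C(T_0)\delta\ \mbox{ on }[\tfrac12,T_0].
\end{equation}
Suppose from now on that it exists on $[0,T]$, with $T\ge T_0$, and that
\begin{equation}\label{H}
|U-\bar U|\le A\ \mbox{ on }[0,T],\qquad [U_t(t)]_{\eta t}\le A\ \mbox{ on }[1,T].
\end{equation}
Restarting Lemma \ref{lem:loc}, we see that the left side of \eqref{loc} is at most $CA$ on $[\frac12,T]$.

\begin{lemma}\label{lem:energy}
For $1\le t_0\le T$ and $|I|\le t_0$, we have $\int_I|U(t_0)-\bar U|^2dx\le C\delta^2t_0$.
\end{lemma}
\begin{proof}
The energy $E=u^2/2-\int_{\bar v}^vp$ is comparable to $|U-\bar U|^2$, and $E_t=(uw)_x-\nu u_x^2$. With $\varphi=e^{-\operatorname{dist}(x,I)/t_0}$,
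\[
\frac{d}{dt}\int\varphi E\le\frac1{t_0}\int\varphi|u|(|p|+\nu|u_x|)-\int\varphi\nu u_x^2\le\frac C{t_0}\int\varphi E .
\]
Integrate this on $[0,t_0]$.
\end{proof}

The next lemma says that weak waves vary slowly on the viscous scale. It is also proved in Appendix \ref{app:A}.

\begin{lemma}\label{lem:slow}
For $T_0/8\le t\le T$, we have $[U_{tt}(t)]_{\eta t}=o(\eta)$.
\end{lemma}

\subsection{Factorization of the active potential}
We first remove the initial layer and the rough part of $v$. Let $\chi(t)\in[0,1]$ be smooth, equal to $0$ for $t\le\frac12$ and to $1$ for $t\ge1$. Define $\tw,\tv,R$ by
\[
\tw=\chi w,\qquad \sigma(\tv)_t=\tw+p(\tv),\quad \tv(0)=\bar v,\qquad R=\tv_{tt}-\tw_{xx}.
\]
For $t\ge1$, the functions $v$ and $\tv$ solve the same ODE, which is exponentially contracting because $p'<0$, and $R=(\tv-v)_{tt}$. Using also Lemma \ref{lem:loc}, we get
\begin{equation}\label{tilde}
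\begin{gathered}
|\tv-\bar v|+|\tv_t|+|\tv_{tt}|\le CA,\\
|v-\tv|+|R|+|v_t-\tv_t|\mathbf 1_{\{t\ge1\}}\le C\delta e^{-ct}.
\end{gathered}
\end{equation}
We extend $\tv$ by $\tv(T,x)$ for $t>T$. Until Section \ref{sec:end}, the coefficients $\nu$, $\Gamma$, $\omega:=-p'/\nu$, $\omega'$ and $\lambda:=\nu'/\nu$ are evaluated on $\tv$. We often omit the variable $x$. Put
\[
\cA a=(\nu a)_t+\omega\nu a=\nu a_t+\Gamma a,\qquad
\theta(t)=\int_0^t\frac{dr}{\nu},\qquad \Omega(t)=\int_0^t\omega\,dr,
\]
and
\[
Ka(t)=\int_0^tk(t,s)a(s)\,ds,\qquad
k(t,s)=\frac{e^{-(\Omega(t)-\Omega(s))}}{\nu(t)\sqrt{\pi(\theta(t)-\theta(s))}}\,\mathbf 1_{\{t>s\}} .
\]

Let $\sE$ be the set of functions in $C_b^\infty([0,T]\times\bbr)$ that vanish for $t$ near $0$. Since $\sqrt\tau\,k(t,t-\tau)$ is smooth, $K$ maps $\sE$ to itself. By the identity $\int_0^1(y(1-y))^{-1/2}dy=\pi$, the kernel of $K^2$ is $e^{-(\Omega(t)-\Omega(s))}/\nu(t)$. Thus
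\[
K^2=\cA^{-1}.
\]
In particular, $K$ is a bijection of $\sE$, and it is injective on finite measures on $[0,T)$.

Let $k_0(\tau)=(\pi\nu_0\tau)^{-1/2}e^{-c_0^2\tau/\nu_0}$ be the kernel for $\tv\equiv\bar v$. Its integral is $1/c_0$. Let also
\[
j(t,s):=-\partial_tk(t,s)=k(t,s)\Big(\lambda\tv_t(t)+\omega(t)+\frac1{2\nu(t)(\theta(t)-\theta(s))}\Big).
\]
With $\tau=t-s>0$ and $\kappa=\omega(\bar v)/4$, \eqref{tilde} gives $\omega\ge2\kappa$ and
\begin{equation}\label{ker}
\begin{gathered}
c\tau^{-1/2}e^{-C\tau}\le k\le C\tau^{-1/2}e^{-2\kappa\tau},\qquad
|k-k_0(\tau)|\le CA\tau^{-1/2}e^{-\kappa\tau},\\
c(1+\tau^{-1})k\le j\le C(1+\tau^{-1})k .
\end{gathered}
\end{equation}

For a function $m(t)$, let $K[m]$ be the operator with kernel
\begin{equation}\label{km}
k[m](t,s)=k(t,s)\Big\{-(\lambda m)(t)-\int_s^t\omega'm\,dr+\frac1{2(\theta(t)-\theta(s))}\int_s^t\lambda m\,d\theta\Big\}.
\end{equation}
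Computing $(\partial_t+\partial_s)k$ and $\partial_xk$, we find $[\partial_t,K]=K[\tv_t]$ and $[\partial_x,K]=K[\tv_x]$ on $\sE$. For $Y=(Y_1,Y_2)\in\sE^2$, write $\curl Y=\partial_tY_1-\partial_xY_2$. Then
\begin{equation}\label{curl}
\curl(KY)=K\curl Y+\cC Y,\qquad \cC Y:=K[\tv_t]Y_1-K[\tv_x]Y_2 .
\end{equation}

We now define
\[
P=(\tv_t,\tw_x),\qquad Q=(K\tw_x,K\tw_t),\qquad g_\pm=K\tw_t\pm\tw_x,\qquad f_\pm=Kg_\pm .
\]
All these functions are bounded by $CA$. Since $\cA\tv_x=\tw_x$ and $\cA\tv_t=\tw_t$, we have
\[
KQ=(\tv_x,\tv_t),\qquad V_\pm:=P\pm Q=(f_\pm,\pm g_\pm).
\]
Note that $\curl P=R$ and $\curl(KQ)=0$. In terms of the operators
\[
\cT_\pm a:=\partial_t(Ka)\mp\partial_xa,
\]
we have $\curl V_\pm=\cT_\pm g_\pm$ and $\curl(KV_\pm)=\cT_\pm f_\pm$. Therefore \eqref{curl} yields
\begin{equation}\label{waves}
\cT_\pm g_\pm=G_\pm:=R\mp K^{-1}\cC Q,\qquad \cT_\pm f_\pm=F:=KR+\cC P .
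\end{equation}

The sources are controlled by determinants. Write $\hat k(r,s)=k(r,s)+k(s,r)$ and $r\vee s=\max(r,s)$.

\begin{lemma}\label{lem:comm}
For $Y\in\sE^2$, $0\le t_1<t_0\le T$ and each $x$,
\[
\int_{t_1}^{t_0}\big(|K^{-1}\cC Y|+|\cC Y|\big)dt\le
C\int_0^{t_0}\!\!\int_0^{t_0}e^{-\kappa(t_1-r\vee s)^+}\hat k(r,s)\,|\det(Q(r),Y(s))|\,dr\,ds .
\]
\end{lemma}
\begin{proof}
Since $(\tv_x,\tv_t)=KQ$,
\[
\cC Y(t)=-\iint k[k(\cdot,r)](t,s)\,\det(Q(r),Y(s))\,dr\,ds .
\]
By \eqref{ker} and the injectivity of $K$, it is enough to write $k[k(\cdot,r)](\cdot,s)=K\mathfrak m$, where $\mathfrak m$ is a measure on $[r\vee s,T)$ with
\begin{equation}\label{meas}
\int e^{\kappa(t-r\vee s)}\,d|\mathfrak m|(t)\le C\hat k(r,s).
\end{equation}

{\bf Step 1)} For $0<a<z$,
\[
\int_a^z\frac{\sqrt a\,dy}{\pi y\sqrt{(y-a)(z-y)}}=\frac1{\sqrt z},\qquad
\int_a^\infty\frac{\sqrt a\,dy}{\pi y\sqrt{y-a}}=1 .
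\]
Hence, for $s<q$, the function $k(\cdot,s)\mathbf 1_{(q,T)}$ is the image under $K$ of the measure
\[
e^{-(\Omega(t)-\Omega(s))}\frac{\sqrt{\theta(q)-\theta(s)}\ \mathbf 1_{\{t>q\}}\,d\theta(t)}{\pi(\theta(t)-\theta(s))\sqrt{\theta(t)-\theta(q)}} .
\]
The integral of $e^{\kappa(t-s)}$ against this measure is at most $e^{-\kappa(q-s)}$. By superposition, for absolutely continuous $b$ we have $b\,k(\cdot,s)=K\mathfrak m$, with $\mathfrak m$ carried by $[s,T)$ and
\begin{equation}\label{mult}
\int e^{\kappa(t-s)}d|\mathfrak m|\le|b(s)|+\int_s^Te^{-\kappa(q-s)}|b'(q)|\,dq .
\end{equation}

{\bf Step 2)} Let $m=k(\cdot,r)$ and $r<s$. On $[s,T]$, $m$ is decreasing and $\int_s^Tm\le Ck(s,r)$. So the first two terms in the braces of \eqref{km} have supremum and variation at most $Ck(s,r)$. The third term is
\[
\frac12\int_0^1(\lambda m)\circ\theta^{-1}\big((1-y)\theta(s)+y\theta(t)\big)\,dy,
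\]
and its supremum and variation are bounded by those of $\lambda m$. Now \eqref{mult} gives \eqref{meas}.

{\bf Step 3)} Let $m=k(\cdot,r)$ and $r>s$. Put $y=\theta(t)-\theta(r)$ and $d=\theta(r)-\theta(s)$. Then $k[m](t,s)=b(t)k(t,r)$, where
\[
b=-\lambda(t)k(t,s)+e^{-(\Omega(r)-\Omega(s))}\sqrt{\frac y{y+d}}\Big(\frac{I_1}{2(y+d)}-I_2\Big),
\]
with $I_1=\int_r^t\lambda m\,d\theta$ and $I_2=\int_r^t\omega'm$. As in Step 2, the first term of $b$ has supremum and variation at most $Ck(r,s)$ on $[r,T]$. We have $|I_i|+y|\partial_yI_i|\le C\sqrt y$. So the second term vanishes at $y=0$, and its $y$-derivative is bounded by
\[
Ce^{-(\Omega(r)-\Omega(s))}\big((y+d)^{-3/2}+(y+d)^{-1/2}\big).
\]
The integral of this bound against $e^{-cy}dy$ is at most $Ck(r,s)$. We conclude by \eqref{mult}, with $r$ in place of $s$.
\end{proof}

Next we compare $f_\pm,g_\pm$ with local quantities. Define
\[
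e_\pm=g_\pm-c_0f_\pm,\qquad r_\pm=u\pm\frac w{c_0},\qquad
\beta=\frac{p''(\bar v)}{4c_0^4}>0,\qquad \Xi=\chi-\beta\tw .
\]
Note that $0\le\Xi\le2$. The function $\Xi$ plays the role of the integrating factor in Lax's Riccati equation \cite{Lax}. We use the notation
\[
\av{a}=\sup_{T_0/4\le t\le T}\ \sup_{|I|=\eta t}\int_I|a(t,x)|\,dx,\qquad
\cM a(t)=\int_0^t\frac{e^{-c(t-s)}}{\sqrt{t-s}}|a(s)|\,ds .
\]
The constant $c$ in $\cM$ may decrease from line to line, so that $\cM\cM a\le C\cM a$.

\begin{lemma}\label{lem:approx}
We have $\av{V_\pm}+\av{\cM V_\pm}\le CA$ and
\[
\av{e_\pm}+\av{\cM e_\pm}+\av{f_\pm-\partial_xr_\pm}+\av{\cT_\pm\Xi-\beta g_\pm}=o(\eta).
\]
\end{lemma}
\begin{proof}
Let $d=A|P|+|P_t|$. By \eqref{H}, \eqref{tilde} and Lemma \ref{lem:slow},
\[
\av{P}+\av{\cM P}\le CA,\qquad \av d+\av{\cM d}=o(\eta).
\]
Here the times $s<t/2$ in $\cM$ contribute $O(te^{-ct})$, by \eqref{loc}.

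For $a\in\sE$, replacing $k$ by $k_0$ and integrating by parts gives
\[
|Ka-a/c_0|\le C\cM(|a_t|+A|a|).
\]
Since $\tw_t=\nu\tv_{tt}+\Gamma\tv_t$ and $|\Gamma-c_0^2|\le CA$, it follows that
\begin{equation}\label{fg}
f_\pm=\tv_t\pm\tw_x/c_0+O(\cM d),\qquad g_\pm=c_0\tv_t\pm\tw_x+O(\cM d).
\end{equation}
This proves all the claims except the one on $\Xi$. For that one, \eqref{km} gives
\[
\cT_\pm\tw=K\tw_t\mp\tw_x+K[\tv_t]\tw=g_\mp+O(d+\cM d).
\]
Also $\cT_\pm\chi=K\chi'+K[\tv_t]\chi$. In the last term, we replace the function $\tv_t$ by its value at time $t$, at the cost $O(\cM d)$. We then freeze the coefficients at $\bar v$, at the cost $O(d)$. The frozen kernel $k[1]$ equals $\partial_{\bar v}k_0$, whose integral is $\partial_{\bar v}(1/c_0)=2c_0\beta$. Thus, by \eqref{fg},
\[
\cT_\pm\chi=2c_0\beta\tv_t+O(d+\cM d+e^{-ct})=\beta(g_++g_-)+O(d+\cM d+e^{-ct}).
\]
Subtracting $\beta\cT_\pm\tw$ ends the proof.
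\end{proof}

\subsection{Estimates for the scalar operators}
Write $(a\wedge b)(r,s)=a(r)b(s)-a(s)b(r)$. In the next lemma, $t_0\le T$, the variables $r,s$ range over $(0,t_0)$, and $\|\cdot\|_1$ is the norm of $L^1((0,t_0)\times\bbr)$.

\begin{lemma}\label{lem:scalar}
For $a\in\sE$, we have almost everywhere
\begin{equation}\label{kato}
\cT_\pm(a^+)\le|\cT_\pm a|,\qquad \cT_\pm|a|\le|\cT_\pm a| .
\end{equation}
If $a,b\in\sE$ have compact support in $x$, then for each fixed $c>0$,
\begin{align}
\iiint\frac{e^{-c|r-s|}}{\sqrt{|r-s|}}\,|a(r)||b(s)|\,dr\,ds\,dx&\le C\|\cT_+a\|_1\|\cT_-b\|_1,\label{trans}\\
\iiint\hat k(r,s)\,|(a\wedge b)(r,s)|\,dr\,ds\,dx&\le C\|\cT_\pm a\|_1\|\cT_\pm b\|_1 .\label{area}
\end{align}
\end{lemma}

Estimate \eqref{trans} comes from the interaction functional of Glimm \cite{Glimm} and Bony \cite{Bony}. Estimate \eqref{area} is a nonlocal counterpart of the area estimate of \cite{BB}. It needs a different argument, which we give in Appendix \ref{app:B}.

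\begin{proof}[Proof of \eqref{kato} and \eqref{trans}]
For $0<h\le\frac12$, let $K_h$ have the kernel $k(t\vee(s+h),s)\mathbf 1_{\{t>s\}}$. Then
\begin{equation}\label{Lh}
L_ha(t):=\partial_tK_ha(t)=k(t+h,t)a(t)-\int_{0<s<t-h}j(t,s)a(s)\,ds .
\end{equation}
Extend $a\in\sE$ by zero to negative times. The difference $(K-K_h)a(t)$ is an integral over $\tau=t-s\in(0,h)$, and the $t$-derivative of its integrand is $O(\tau^{-1/2})$. Hence $L_ha\to\partial_tKa$ uniformly. Since $j\ge0$,
\[
L_h(a^+)\le\mathbf 1_{\{a>0\}}L_ha,\qquad L_h|a|\le\sgn(a)L_ha .
\]
Letting $h\to0$ gives \eqref{kato} in distributions. It holds almost everywhere because $a^+$, $|a|$ and their images under $K$ are Lipschitz. For compactly supported $a$, integrating \eqref{kato} over strips and half-strips gives
\begin{equation}\label{L1}
\sup_{t\le t_0}\int K|a|\,dx\le\|\cT_\pm a\|_1,\qquad
\sup_x\int_0^{t_0}|a|\,dt\le\|\cT_\pm a\|_1 .
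\end{equation}

For an integer $n\ge0$, set $\Psi(t,x)=\int_{-\infty}^x(K|b|)(t-n,y)\,dy$. Then $0\le\Psi\le\|\cT_-b\|_1$ and $\Psi_t\le\|\cT_-b(t-n)\|_{L^1(\bbr)}$. By \eqref{kato},
\[
\frac d{dt}\int\Psi K|a|\,dx+\int\Psi_x|a|\,dx\le\int\big(\Psi_tK|a|+\Psi|\cT_+a|\big)dx .
\]
Integrating in time and using \eqref{L1}, we get
\[
\iint|a(r)|\,(K|b|)(r-n)\,dr\,dx\le2\|\cT_+a\|_1\|\cT_-b\|_1 .
\]
By the lower bound on $k$, the region $n<r-s\le n+1$ contributes at most $Ce^{-cn}\|\cT_+a\|_1\|\cT_-b\|_1$ to \eqref{trans}. We sum over $n$. The region $s>r$ is symmetric.
\end{proof}

\subsection{Interaction estimate}
By a cell at time $t_0$ we mean a square $D=[t_0-\Lambda,t_0]\times[x_0,x_0+\Lambda]$ with $\Lambda=\eta t_0$.

\begin{proposition}\label{prop:int}
For every cell $D$ at a time $t_0\in[T_0/2,T]$, we have $\iint_D|G_\pm|=o(\eta^2)$.
\end{proposition}
\begin{proof}
{\bf Step 1)} Let $N(t_1)$ be the supremum of $\iint_D(|F|+|G_+|+|G_-|)$ over the cells at times in $[1,t_1]$. The integrand is bounded, so $N$ is continuous. By \eqref{early}, \eqref{tilde} and Lemma \ref{lem:comm}, $N(T_0)\le C(T_0)\delta\le\eta^3$.

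Fix a cell $D$ at a time $t_0\in[T_0/2,t_1]$. In this proof we discard terms of size $C\Lambda^2e^{-c\Lambda}$, which are smaller than $\eta^3$ when $T_0$ is large. The contribution of $R$ is of this size. So is the contribution of $\min(r,s)<t_0-2\Lambda$ in Lemma \ref{lem:comm}, because $P,Q$ are bounded. Thus
\begin{equation}\label{GF}
\begin{aligned}
\iint_D|G_\pm|&\le C\iiint_{D'}\hat k\,|\det(Q(r),Q(s))|+\eta^3,\\
\iint_D|F|&\le C\iiint_{D'}\hat k\,|\det(Q(r),P(s))|+\eta^3,
\end{aligned}
\end{equation}
where $D'=[t_0-2\Lambda,t_0]^2\times[x_0,x_0+\Lambda]$.

Take a smooth $\zeta(t,x)\in[0,1]$ with $|\nabla\zeta|\le C/\Lambda$. We require that $\zeta=1$ for $t\ge t_0-3\Lambda$, $x\in[x_0,x_0+\Lambda]$, and that $\zeta$ is supported in $\{t\ge t_0-4\Lambda,\ |x-x_0|\le2\Lambda\}$. By \eqref{Lh},
\[
\cT_\pm(\zeta a)=\zeta\cT_\pm a\mp\zeta_xa+\int_0^tj(t,s)(\zeta(t)-\zeta(s))a(s)\,ds .
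\]
The last term is supported in the same set, and it is bounded by $C\Lambda^{-1}\cM a$. The part $t\le t_0$ of that set is covered by a bounded number of cells at times not exceeding $t_0$. So \eqref{waves} and Lemma \ref{lem:approx} give
\begin{equation}\label{cut}
\begin{aligned}
\|\cT_\pm(\zeta f_\pm)\|_1+\|\cT_\pm(\zeta g_\pm)\|_1&\le C(N(t_1)+A),\\
\|\cT_\pm(\zeta e_\pm)\|_1&\le CN(t_1)+o(\eta).
\end{aligned}
\end{equation}

Insert $P=\frac12(V_++V_-)$ and $Q=\frac12(V_+-V_-)$ in \eqref{GF}. The determinants with equal signs are $\pm f_\pm\wedge g_\pm$, and we bound them by \eqref{area}. The others are bounded by \eqref{trans}. This gives
\[
N(t_1)\le C(N(t_1)+A)^2+C\eta^3,\qquad T_0\le t_1\le T .
\]
By continuity, $N(T)\le CA^2$. The two right sides of \eqref{cut} are therefore at most $CA$ and $o(\eta)$, respectively.

{\bf Step 2)} We now use the antisymmetry of $\det(Q(r),Q(s))$. Since $f_\pm\wedge g_\pm=f_\pm\wedge e_\pm$,
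\[
4\det(Q(r),Q(s))=f_+\wedge e_+-f_-\wedge e_--W,
\]
where
\[
W=\det(V_+(r),V_-(s))-\det(V_+(s),V_-(r)).
\]
By \eqref{area}, the first two terms contribute $CA\cdot o(\eta)$ to \eqref{GF}.

To bound $W$, put $h_\pm=Kf_\pm$, $z_\pm=|e_\pm|+A|f_\pm|$ and $\hat z_\pm=z_\pm+\cM z_\pm$. Omitting the signs, we have
\[
f=c_0h+Ke,\qquad g=c_0^2h+c_0Ke+e,\qquad \nu h_t=g-\Gamma h .
\]
Hence
\[
|V_\pm-c_0h_\pm(1,\pm c_0)|+|\partial_th_\pm|\le C\hat z_\pm .
\]
It follows that $W$ equals $-2c_0^3\,h_+\wedge h_-$ up to terms bounded by $C\hat z_\pm\cdot(|V_\mp|+|h_\mp|)$, with one factor taken at $r$ and the other at $s$. Moreover,
\[
|(h_+\wedge h_-)(r,s)|\le C\sum_\pm|h_\mp(s)|\,\Big|\int_s^r\hat z_\pm\Big|,\qquad |h_\mp|\le C\cM V_\mp .
\]
A convolution of kernels of the form $|\tau|^{-1/2}e^{-c|\tau|}$ is bounded by a kernel of the same form. We apply Fubini's theorem and discard the times before $t_0-3\Lambda$ as in Step 1. This yields
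\[
\iiint_{D'}\hat k|W|\le C\sum_\pm\iiint_{r,s<t_0}\frac{e^{-c|r-s|}}{\sqrt{|r-s|}}(\zeta z_\pm)(r)\,|\zeta V_\mp|(s)+\eta^3 .
\]
By \eqref{trans}, the right side is at most $C(o(\eta)+A^2)A+\eta^3=o(\eta^2)$.
\end{proof}

\subsection{Uniform one-sided bound}

\begin{proposition}\label{prop:ol}
There is $C_0$, depending only on $p,\nu,\bar v$, such that for $T_0\le t_0\le T$ and $|I|=\eta t_0$,
\[
\int_I\Big(\partial_xr_\pm(t_0,x)-\frac{C_0}{t_0}\Big)^+dx=o(\eta).
\]
\end{proposition}
\begin{proof}
We treat $r_-$. The case of $r_+$ follows from the symmetry $(x,u)\mapsto(-x,-u)$. Let $\Lambda=\eta t_0$, $I=[x_0,x_2]$ and $x_1=x_0-c_0t_0/4$. On the rectangle $[0,t_0]\times[x_1,x_2]$, consider
\[
Z:=\beta(x-x_1)g_--\Xi .
\]
Then $Z\le0$ on $x=x_1$. By \eqref{waves},
\begin{equation}\label{Z}
\cT_-Z=\beta(x-x_1)G_--(\cT_-\Xi-\beta g_-).
\end{equation}

By \eqref{ker}, there is $C_1$ with $|\int_s^\infty k(t,s)\,dt-1/c_0|\le C_1A$. Let $\Phi$ be smooth and nonincreasing, equal to $1$ on $(-\infty,1/c_0]$ and to $0$ on $[1+1/c_0,\infty)$. Put
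\[
\varphi(t,x)=\Phi\Big(\frac{|t-t_0-(x-x_0)/c_0|-C_1A(x_2-x)}{\Lambda}\Big).
\]
This function is smooth for $x\le x_2$, it equals $1$ on $\{t_0\}\times I$, and
\begin{equation}\label{phi}
\varphi_x+\varphi_t/c_0=-C_1A|\varphi_t|,\qquad \Lambda|\varphi_t|+\Lambda^2|\varphi_{tt}|\le C .
\end{equation}
Let $\Sigma$ be the set of points of the rectangle within time distance $\Lambda$ of the support of $\varphi$. It lies in $\{t\ge t_0/2\}$, its sections at fixed time have length at most $CB\Lambda$, and it is covered by $CB/\eta$ cells at times in $[t_0/2,t_0]$.

We test the maximum principle \eqref{kato} for $Z^+$ against $\varphi$. The boundary terms at $t=0$ and $x=x_1$ vanish, and the one at $x=x_2$ has a favorable sign. Hence
\begin{equation}\label{test}
\int_IK(Z^+)(t_0,x)\,dx\le\iint_\Sigma|\cT_-Z|+\iint Z^+\Psi,
\end{equation}
where
\[
\Psi(s,x)=\varphi_x(s,x)+\int_s^{t_0}k(t,s)\varphi_t(t,x)\,dt .
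\]
By \eqref{Z}, Proposition \ref{prop:int} and Lemma \ref{lem:approx},
\[
\iint_\Sigma|\cT_-Z|\le Ct_0\frac B\eta\,o(\eta^2)+CBt_0\,o(\eta)=t_0\,o(\eta).
\]
In $\Psi$, we extend the integral to $(s,\infty)$ and replace $\varphi_t(t,x)$ by $\varphi_t(s,x)$. By \eqref{phi} and the choice of $C_1$, the resulting expression is nonpositive. Therefore
\[
\Psi\le C\Lambda^{-2}+C\Lambda^{-1}e^{-c(t_0-s)},
\]
while $|\Psi|\le Ce^{-c\Lambda}$ outside $\Sigma$. Since $Z^+\le Ct_0|g_-|$ and $\av{g_-}\le CA$,
\[
\iint Z^+\Psi\le Ct_0\Big(BA\Big(\frac{t_0}{\Lambda^2}+\frac1\Lambda\Big)+t_0^2e^{-c\Lambda}\Big)=t_0\,o(\eta),
\]
because $T_0$ is chosen after $\eta$.

So the left side of \eqref{test} is $t_0\,o(\eta)$. On $I$ we have $x-x_1\ge c_0t_0/4$ and
\[
K(Z^+)\ge(KZ)^+\ge\big(\beta(x-x_1)f_--C\big)^+ .
\]
This proves the claim with $f_-$ in place of $\partial_xr_-$. Lemma \ref{lem:approx} bounds the difference.
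\end{proof}

\subsection{Conclusion}\label{sec:end}
{\bf Step 1)} Let $T_0\le t\le T$ and $|I|=\eta t$. By Proposition \ref{prop:ol}, $\int_I(\partial_xr_\pm)^+\le(C_0+1)\eta$. By Lemma \ref{lem:energy}, \eqref{def-w} and \eqref{H},
\[
\frac1{|I|}\int_I|r_\pm|\,dx\le C\Big(\frac\delta{\sqrt\eta}+\frac A{\eta t}\Big)\le\eta .
\]
So each $x$ has, within distance $\eta t$ on either side, a point where $|r_\pm|\le\eta$. The point on the left bounds $r_\pm(t,x)$ from above, and the point on the right bounds it from below. Thus $|r_\pm|\le C\eta$. Since $|\partial_xr_\pm|=2(\partial_xr_\pm)^+-\partial_xr_\pm$, we obtain
\begin{equation}\label{final}
|u|+|w|\le C\eta,\qquad \int_I(|u_x|+|w_x|)\,dx\le C\eta .
\end{equation}
By \eqref{early} and the ODE $\sigma(v)_t=w+p(v)$, also $|v-\bar v|\le C\eta$ on $[0,T]$.

Recall that $\partial_xu_t=v_{tt}$, $\partial_xw_t=u_{tt}$ and $w_t=\nu v_{tt}+\Gamma v_t$, with $\Gamma$ close to $c_0^2$. The Poincar\'e inequality for $u_t$ and $w_t$ on a unit interval $J$ then gives
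\[
\|U_t\|_{L^2(J)}\le C\big(\|U_t\|_{L^1(J)}+\|U_{tt}\|_{L^2(J)}\big).
\]
By \eqref{final} and Lemma \ref{lem:slow}, $[U_t(t)]_{\eta t}\le C\eta$ on $[T_0,T]$. The same bound holds on $[1,T_0]$ by \eqref{early}.

None of these constants depends on $B$. Taking $B$ large, we have improved $A$ to $A/2$ in \eqref{H}. By continuity and Lemma \ref{lem:loc}, the solution is global and \eqref{H} holds for all $T$.

Covering an arbitrary interval by intervals of length $\eta t$, we get \eqref{main1} for $t\ge T_0$ from \eqref{final}. For $\frac12\le t\le T_0$, it follows from \eqref{early}. Finally, \eqref{main2} follows from \eqref{tilde} and
\[
|\tv_x(t)|=|K^2\tw_x(t)|\le C\int_{1/2}^te^{-c(t-s)}|w_x(s)|\,ds .
\]
Periodicity is preserved by uniqueness.

{\bf Step 2)} For $U_0\in L^\infty$, let $U^n$ be the solutions with mollified data. By \eqref{loc}, $u^n$ and $w^n$ are equi-Lipschitz for $t\ge t_1>0$. By the energy identity, $u_x^n$ and $w^n$ are bounded in $L^2_{loc}([0,\infty)\times\bbr)$. The functions $W^n=\int_0^tw^n\,ds$ satisfy $W_x^n=u^n-u_0^n$ and $W^n_t=w^n$, so they are locally equicontinuous.

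Along a subsequence, $u^n,w^n,\tv^n$ converge locally uniformly for $t>0$, and $W^n$ does so for $t\ge0$. We have
\begin{equation}\label{rep}
\sigma(v^n)=\sigma(v_0^n)+W^n+\int_0^tp(v^n)\,ds .
\end{equation}
By Gr\"onwall's lemma, $v^n(t,x)$ converges for all $t$ and almost every $x$. The limit is a weak solution, and it inherits the estimates, the local energy inequality and periodicity. Theorem \ref{thm:main} is proved.

\begin{proof}[Proof of Corollary \ref{cor}]
(i) Apply \eqref{main1} and \eqref{main2} to an interval of $n$ periods, and let $n\to\infty$. The variation per period of $u$ and $\tv$ is then at most $CL/t$. The mean of $U$ is conserved, and $e^{-ct/\eps}\le C\eps/t$.

(ii) For $t\ge t_1>0$ and $\eps\le t_1$, \eqref{main1} bounds $U^\eps_t=(u^\eps_x,w^\eps_x)$ in $L^1_{loc}(\bbr)$. Together with \eqref{main2} and Helly's theorem, this gives the convergence and \eqref{GL}. By the local energy inequality, $\sqrt\eps\,u^\eps_x$ is bounded in $L^2_{loc}([0,\infty)\times\bbr)$. So the viscous fluxes vanish in the limit, both in \eqref{NS} and in the energy inequality.
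\end{proof}

\appendix

\section{Proof of Lemmas \ref{lem:loc} and \ref{lem:slow}}\label{app:A}

\begin{proof}[Proof of Lemma \ref{lem:loc}]
Local existence and uniqueness for bounded smooth data away from the vacuum are classical \cite{It}. The solution continues as long as $v$ stays near $\bar v$ and $w,w_x$ stay bounded. Indeed, the ODE in \eqref{ids} then bounds $v_t$ and $v_x$, and all higher derivatives follow from this ODE and Schauder estimates for $w$. So only the a priori bounds are needed.

Let $\|\cdot\|$ be the norm of $L^2(\varphi\,dx)$, where $\varphi=e^{-|x-x_0|}$. All estimates below are uniform in $x_0$.

{\bf Step 1)} Put $m(t)=\|v(t)-\bar v\|_{L^\infty}$. While $m$ is small, the energy estimate for $u_t=(\nu u_x-p)_x$ gives
\[
\|u(t)\|^2+\int_0^t\|w\|^2ds\le C\Big(a^2+\int_0^tm^2ds\Big).
\]
The function $W=\int_0^tw\,ds$ has $W_x=u-u_0$, so $|W(t,x_0)|^2$ obeys the same bound. The identity \eqref{rep}, written for $v$, and Gr\"onwall's lemma give $m\le Ca$ and $\int_0^1\|w\|^2\le Ca^2$.

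The local boundedness theorem for uniformly parabolic equations in divergence form \cite[Chapter III]{LSU} bounds $|u(t,x_0)|$ by $C(\sup|u_0|+\sup|p|+\sup_t\|u\|)$. Hence $|u|\le Ca$.

{\bf Step 2)} We estimate $w$ from its equation, as in \cite{CDNP,KV}. Note that $|v_t|\le C(|w|+a)$ and $|\Gamma|\le C(1+|w|)$. Let $S=\sup_{t,x_0}t\|w(t)\|^2$. Sobolev's inequality on unit intervals gives
\[
\int\varphi|w|^3\le C\sqrt{S/t}\,\|w\|(\|w\|+\|w_x\|),\qquad
\int\varphi w^4\le C(S/t)(\|w\|^2+\|w_x\|^2).
\]
Multiplying the last equation of \eqref{ids} by $t\varphi w/\nu$, we find
\[
t\|w(t)\|^2+\int_0^ts\|w_x\|^2ds\le Ca^2(1+S).
\]
Hence $S\le Ca^2$. Multiplying instead by $-t^2(\varphi w_x)_x$, we find
\[
t^2\|w_x(t)\|^2+\int_0^ts^2(\|w_{xx}\|^2+\|w_t\|^2)\,ds\le Ca^2 .
\]
Thus $|w|+|v_t|\le Ca/t$.

Since $w_{xx}=v_{tt}=(w_t-\Gamma v_t)/\nu$, the function $y=w_t$ satisfies $|y_t-\nu y_{xx}|\le C(t_1)(|y|+a)$ for $t\ge t_1/2$. The same two multipliers, with $t-t_1/2$ in place of $t$, give $\|y\|+\|y_x\|\le C(t_1)a$ for $t\ge t_1$. This bounds $w_t$ and $w_{xx}=v_{tt}$ pointwise, and hence $w_x$. Since $u_{tt}=y_x$, \eqref{loc} follows.
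\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:slow}]
The function $U_t$ solves, with $H=0$, the linear system
\begin{equation}\label{lin}
\phi_t=\psi_x,\qquad \psi_t=z_x,\qquad z=\Gamma\phi+\nu\psi_x+H .
\end{equation}
The coefficients are evaluated on $v$. For $t\ge1$ they satisfy
\[
|\Gamma-c_0^2|+|\nu-\nu_0|+|\Gamma_t|+|\nu_t|\le CA .
\]
Fix $\ell\ge2$. We work on $[t-\ell,t]$, and denote the elapsed time by $\tau\in[0,\ell]$.

{\bf Step 1)} Let $Y=(\phi,\psi)$ solve \eqref{lin}, and let $\|\cdot\|$ be the $L^2$ norm after multiplication by $e^{b|x-n|}$, where $|b|\le1$ and $n\in\mathbb Z$. Then
\begin{equation}\label{linE}
\begin{aligned}
&\sup_\tau\big(\|Y\|^2+\tau^2\|Y_t\|^2\big)+\int_0^\ell\big(\|\psi_x\|^2+\tau^2\|\psi_{xt}\|^2\big)d\tau\\
&\qquad\le e^{C\ell}\Big(\|Y|_{\tau=0}\|^2+\int_0^\ell\big(\|H\|^2+\tau^2\|H_t\|^2\big)d\tau\Big).
\end{aligned}
\end{equation}
Indeed, testing \eqref{lin} with $Y$ bounds the terms without $\tau$. Next, $z_t=\nu z_{xx}+H_t+O(|\phi|+|\psi_x|)$, and testing this with $\tau z/\nu$ bounds $\int\tau\|Y_t\|^2$. Finally, we differentiate \eqref{lin} in time and test with $\tau^2Y_t$.

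{\bf Step 2)} Let $H=0$, and let $Y|_{\tau=0}$ be supported in $[n,n+1]$ with unit $L^2$ norm. Let $Y^0$ solve the same problem with the coefficients $c_0^2,\nu_0$. Then $Y-Y^0$ solves the constant coefficient system with $H=(\Gamma-c_0^2)\phi+(\nu-\nu_0)\psi_x$. By \eqref{linE}, at $\tau=\ell$,
\[
\|e^{|x-n|}(Y-Y^0)_t\|_{L^2}\le e^{C\ell}A,\qquad \|e^{|x-n|}Y^0_t\|_{L^2}\le e^{C\ell}.
\]
The symbol $L(\xi)$ of the constant coefficient system satisfies the Shizuta-Kawashima bound $|e^{\tau L(\xi)}|\le Ce^{-c\tau\min(1,\xi^2)}$, see \cite{SK}. Also $|L(\xi)e^{L(\xi)}|\le C\min(1,|\xi|)$; for large $\xi$ this is the estimate of Step 1 with $b=0$. The Fourier transform of the datum is bounded in $L^2\cap L^\infty$, so $\|Y_t^0\|_{L^2}\le C\ell^{-3/4}$ at $\tau=\ell$.

For $Y_t^0$, we use this bound and the Cauchy-Schwarz inequality where $|y-n|\le C'\ell$, and the weighted bound elsewhere. With $C'$ large, we obtain at $\tau=\ell$
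\[
\int e^{|y-n|/\ell}\,\|Y_t\|_{L^2(y,y+1)}\,dy\le C\ell^{-1/4}+e^{C\ell}A .
\]

{\bf Step 3)} We split $U_t(t-\ell)$ along the intervals $[n,n+1]$ and add the corresponding solutions. By \eqref{linE} with $b=-1$, the sum is $U_t$. If $|I|=\eta t\ge\ell$, then \eqref{H} gives
\begin{align*}
\int_I\|U_{tt}(t)\|_{L^2(y,y+1)}dy
&\le(C\ell^{-1/4}+e^{C\ell}A)\sum_ne^{-\operatorname{dist}(n,I)/\ell}\|U_t(t-\ell)\|_{L^2(n,n+1)}\\
&\le C(\ell^{-1/4}+e^{C\ell}A)A .
\end{align*}
We choose $\ell$ large, then $\eta$ small, then $T_0\ge8\ell/\eta$.
\end{proof}

\section{Proof of the estimate \eqref{area}}\label{app:B}

We argue by duality. The dual solution is bounded by a maximum principle with added variables, in the spirit of Ishii-Lions \cite{IL} and of the coupling method for jump processes. The proof uses only \eqref{ker}, \eqref{Lh} and \eqref{L1}, so by reflection in $x$ it suffices to treat $\cT_-$.

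{\bf Step 1)} Fix $0<h\le\frac12$. Since $k(s+h,s)=\int_{s+h}^\infty j(q,s)\,dq$, the adjoint of $-L_h$ is the bounded operator
\[
\cG\phi(s)=\int_{s+h}^\infty j(q,s)\big(\phi(q)-\phi(s)\big)\,dq .
\]
On functions of several time variables, $\cG$ denotes the sum of its actions in each variable. Let $Z=a\wedge b$, and set
\[
\Phi(r,s,x)=k\big((r\vee s)+h,\min(r,s)\big)\sgn Z(r,s,x)\quad\mbox{for }r,s\in[0,t_0],
\]
with $\Phi=0$ elsewhere in $[0,\infty)^2$. Take $X$ to the right of the supports of $a,b$, and solve, in the space of bounded Borel functions,
\[
-\partial_xH=\cG H+\Phi\quad(x<X),\qquad H|_{x=X}=0 .
\]
The function $H$ is antisymmetric in $(r,s)$ and vanishes for $r\vee s>t_0$. Put $\cT^h=L_h+\partial_x$. Integrating $\frac d{dx}\iint HZ$ in $x$, we get
\[
\iiint\Phi Z=\iiint H\,\big(\cT^ha\wedge b+a\wedge\cT^hb\big).
\]
Recall that $\cT^ha\to\cT_-a$ and $\cT^hb\to\cT_-b$ in $L^1$. By \eqref{L1} and monotone convergence, \eqref{area} follows once we prove $|H|\le C$ uniformly in $h$.

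{\bf Step 2)} Put $d=|r-s|+h$. Take Lipschitz functions $\zeta_0,\zeta_1$ with values in $[0,1]$ such that $\zeta_0=1$ on $[0,3]$, $\zeta_0=0$ on $[4,\infty)$, $\zeta_1=1$ on $[2,3]$, and $\zeta_1=0$ outside $(1,4)$. For constants $1\ll M_1\ll M_2\ll M_3$, define
\begin{gather*}
m(r,s)=M_3+M_1\min(|r-s|,2),\qquad
\xi(r,s,t)=\zeta_0(d)\,\zeta_1\Big(\frac{t-r\vee s}{d}\Big),\\
n(r,s,t)=m(r,t)+m(s,t)-M_2\,\xi(r,s,t),\qquad
E(r,s,t)=H(r,t)-H(s,t).
\end{gather*}
Let $\varrho(x)\ge0$ be the least number such that $H-m\le\varrho$ and $E-n\le2\varrho$ everywhere. Let $J=3\sup k(s+h,s)$. We claim that
\begin{align}
(-\partial_x+J)(H-m)&\le J\varrho\qquad\mbox{everywhere},\label{c1}\\
(-\partial_x+J)(E-n)&\le2J\varrho\qquad\mbox{where }\xi>0.\label{c2}
\end{align}
Granting this, $H-m\le J\int_x^X\varrho$ everywhere, and $E-n\le2J\int_x^X\varrho$ where $\xi>0$. Where $\xi=0$, the second bound follows from the first and antisymmetry. Hence $\varrho\le J\int_x^X\varrho$, so $\varrho=0$ and $|H|\le M_3+2M_1$.

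Two facts are used below. First, $(\cG+J)\phi$ is an integral of values of $\phi$ against a nonnegative measure of mass $J$. Second, let $d\le4$ and $I=r\vee s+[2d,3d]$. By \eqref{ker},
\begin{equation}\label{common}
j(q,r),\ j(q,s)\ge c_1d^{-3/2},\qquad\forall q\in I .
\end{equation}
So the jumps $r\to q$ and $s\to q$ can be paired, with total rate $c_1d^{-1/2}$.

{\bf Step 3)} We prove \eqref{c1}. Its left side is $(\cG+J)(H-m)+\cG m+\Phi$.

Suppose that $|r-s|\ge2$, so that $m$ is maximal at $(r,s)$. A jump of the smaller variable into $r\vee s+[h,1]$ lowers $m$ by at least $M_1$. Since $j\ge ck$, the rate of such jumps is at least $c\,k((r\vee s)+h,\min(r,s))\ge c|\Phi|$. So $\cG m+\Phi\le0$ for $M_1$ large, and \eqref{c1} holds.

Suppose that $|r-s|<2$. For $q\in I$ we have $\xi(r,s,q)=1$, and by antisymmetry
\[
(H-m)(q,s)+(H-m)(r,q)=(E-n)(r,s,q)-M_2\le2\varrho-M_2 .
\]
By \eqref{common}, $(\cG+J)(H-m)\le J\varrho-c_1M_2d^{-1/2}$. Since $\cG m\le CM_1$, $|\Phi|\le Cd^{-1/2}$ and $d\le3$, we get \eqref{c1} for $M_2$ large.

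{\bf Step 4)} We prove \eqref{c2}. Its left side is
\[
(\cG+J)(E-n)+\cG n+\Phi(r,t)-\Phi(s,t).
\]
Where $\xi>0$, we have $d<4$ and $d<t-r\vee s<4d$. At such a point, moving one variable by $\tau$ changes $\xi$ by at most $C\min(1,\tau/d)$. Since $j\le C\tau^{-3/2}e^{-c\tau}$,
\[
\cG n+|\Phi(r,t)|+|\Phi(s,t)|\le C(M_1+M_2)d^{-1/2}.
\]
Now $E(q,s,t)+E(r,q,t)=E(r,s,t)$, and $2M_3-M_2\le n\le2M_3+4M_1$. Therefore
\[
(E-n)(q,s,t)+(E-n)(r,q,t)\le2\varrho+2M_3+4M_1-2(2M_3-M_2)\le4\varrho-M_3 .
\]
By \eqref{common}, $(\cG+J)(E-n)\le2J\varrho-c_1M_3d^{-1/2}$. This gives \eqref{c2} for $M_3$ large. The constants $M_1,M_2,M_3$ depend only on those in \eqref{ker}, so \eqref{area} is proved.

\begin{thebibliography}{99}

\bibitem{BB}
S.~Bianchini and A.~Bressan.
\newblock Vanishing viscosity solutions of nonlinear hyperbolic systems.
\newblock {\em Ann. of Math.}, 161:223--342, 2005.

\bibitem{BCM}
S.~Bianchini, R.~M. Colombo, and F.~Monti.
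\newblock $2\times2$ systems of conservation laws with $L^\infty$ data.
\newblock {\em J. Differential Equations}, 249:3466--3488, 2010.

\bibitem{Bony}
J.-M. Bony.
\newblock Solutions globales born\'ees pour les mod\`eles discrets de l'\'equation de Boltzmann, en dimension 1 d'espace.
\newblock {\em Journ\'ees \'Equations aux d\'eriv\'ees partielles}, 1987.

\bibitem{Br}
A.~Bressan.
\newblock One dimensional hyperbolic conservation laws: past and future.
\newblock arXiv:2310.16707.

\bibitem{CKV}
G.~Chen, M.-J. Kang, and A.~F. Vasseur.
\newblock From Navier-Stokes to BV solutions of the barotropic Euler equations.
\newblock arXiv:2401.09305.

\bibitem{CP}
G.-Q. Chen and M.~Perepelitsa.
\newblock Vanishing viscosity limit of the Navier-Stokes equations to the Euler equations for compressible fluid flow.
\newblock {\em Comm. Pure Appl. Math.}, 63:1469--1504, 2010.

\bibitem{CDNP}
P.~Constantin, T.~D. Drivas, H.~Q. Nguyen, and F.~Pasqualotto.
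\newblock Compressible fluids and active potentials.
\newblock {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 37:145--180, 2020.

\bibitem{Glimm}
J.~Glimm.
\newblock Solutions in the large for nonlinear hyperbolic systems of equations.
\newblock {\em Comm. Pure Appl. Math.}, 18:697--715, 1965.

\bibitem{GL}
J.~Glimm and P.~D. Lax.
\newblock Decay of solutions of systems of nonlinear hyperbolic conservation laws.
\newblock {\em Mem. Amer. Math. Soc.}, 101, 1970.

\bibitem{HJ1}
B.~Haspot and A.~Jana.
\newblock Vanishing viscosity limit for $n\times n$ hyperbolic system of conservation laws in 1-d with nonlinear viscosity: Part-I Uniform BV estimates.
\newblock arXiv:2512.15620.

\bibitem{HJ2}
B.~Haspot and A.~Jana.
\newblock Oleinik estimate for a class of Temple systems via vanishing viscosity limit.
\newblock arXiv:2611.34833.

\bibitem{Hoff}
D.~Hoff.
\newblock Construction of solutions for compressible, isentropic Navier-Stokes equations in one space dimension with nonsmooth initial data.
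\newblock {\em Proc. Roy. Soc. Edinburgh Sect. A}, 103:301--315, 1986.

\bibitem{IL}
H.~Ishii and P.-L. Lions.
\newblock Viscosity solutions of fully nonlinear second-order elliptic partial differential equations.
\newblock {\em J. Differential Equations}, 83:26--78, 1990.

\bibitem{It}
N.~Itaya.
\newblock On the Cauchy problem for the system of fundamental equations describing the movement of compressible viscous fluid.
\newblock {\em K\=odai Math. Sem. Rep.}, 23:60--120, 1971.

\bibitem{KV}
M.-J. Kang and A.~F. Vasseur.
\newblock Global smooth solutions for 1D barotropic Navier-Stokes equations with a large class of degenerate viscosities.
\newblock {\em J. Nonlinear Sci.}, 30:1703--1721, 2020.

\bibitem{LSU}
O.~A. Ladyzhenskaya, V.~A. Solonnikov, and N.~N. Ural'tseva.
\newblock {\em Linear and Quasilinear Equations of Parabolic Type}.
\newblock Amer. Math. Soc., 1968.

\bibitem{Lax}
P.~D. Lax.
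\newblock Development of singularities of solutions of nonlinear hyperbolic partial differential equations.
\newblock {\em J. Math. Phys.}, 5:611--613, 1964.

\bibitem{LY}
T.-P. Liu and S.-H. Yu.
\newblock Navier-Stokes equations in gas dynamics: Green's function, singularity, and well-posedness.
\newblock {\em Comm. Pure Appl. Math.}, 75:223--348, 2022.

\bibitem{Ol}
O.~A. Oleinik.
\newblock Discontinuous solutions of non-linear differential equations.
\newblock {\em Uspekhi Mat. Nauk}, 12(3):3--73, 1957.

\bibitem{SK}
Y.~Shizuta and S.~Kawashima.
\newblock Systems of equations of hyperbolic-parabolic type with applications to the discrete Boltzmann equation.
\newblock {\em Hokkaido Math. J.}, 14:249--275, 1985.

\end{thebibliography}
\end{document}
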